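\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\numberwithin{equation}{section}

\title{A product formula for quantum Schubert intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

This paper evaluates a sum of Euler characteristics of spaces of
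rational curves that satisfy Schubert conditions. Let $V=\C^n$. A
permutation $w\in S_n$ and a complete flag $E$ in $V$ determine the
Schubert cell
\[
X^\circ_w(E)=\bigl\{F\in\Fl(V)\mid
\dim(F_p\cap E_q)=\#\{i\le p\mid w(i)\le q\}\ \ \forall\,p,q\bigr\},
\]
of dimension $\ell(w)$. For a sequence $d=(d_1,\dots,d_{n-1})$ of
non-negative integers, let $Q_d$ be Laumon's space of flags of
subsheaves
\[
F_1\subset F_2\subset\dots\subset F_n=V\otimes\cO_{\PP^1},
\]
where $F_i$ has rank $i$ and degree $-d_i$. This is a non-singular
compactification of the space of maps $\PP^1\to\Fl(V)$ of degree $d$
\cite{La2}.

Fix $m\ge3$ distinct points $z_1,\dots,z_m$ of $\PP^1$, permutations
$w=(w_1,\dots,w_m)$, and general flags $E^1,\dots,E^m$. Let
$Z_d(w)\subset Q_d$ consist of those $F$ which are flags of subbundles
near each $z_j$ and satisfy $F(z_j)\in X^\circ_{w_j}(E^j)$. By
Kleiman's theorem \cite{Kl}, $Z_d(w)$ is empty or non-singular of pure
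dimension
\[
e=2\sum_i d_i+\sum_j\ell(w_j)-(m-1)\tbinom n2 .
\]
With $\chi$ the topological Euler characteristic, set
\[
c_d(w)=(-1)^e\,\chi\bigl(Z_d(w)\bigr).
\]
We prove that these integers are non-negative and that
\begin{equation}\label{eq:main}
\sum_d c_d(w)=\prod_{k=2}^n k^{\,(m-2)(k-1)-1}.
\end{equation}
In particular the sum does not depend on the permutations. For three
conditions it is $1\cdot3\cdot16\cdot125\cdots n^{n-2}$. We also find
an action of $S_n$ on the pairs $(d,w)$ that preserves $c_d(w)$,
although it changes the degree and the dimension.

Many familiar numbers are among the $c_d(w)$. When $e=0$ they are the
Gromov--Witten invariants that define the small quantum cohomology of
$\Fl(V)$. When also $d=0$ and $m=3$, they are the structure constants
for Schubert polynomials. By \cite{BSY}, these include the quiver
coefficients that Buch and Fulton introduced in \cite{BF}. When $d=0$,
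$m=3$ and $e$ is arbitrary, they are, up to sign, the structure
constants for Segre--Schwartz--MacPherson classes of Schubert cells.
Their non-negativity in this case is a theorem of Sch\"urmann, Simpson,
and Wang \cite{SSW}.

Buch and Fulton asked for a positive description of their coefficients,
and one was found by Knutson, Miller, and Shimozono \cite{KMS}. Positive
formulas for all the classical structure constants of $\Fl(V)$ have
recently been given by Spink and Tewari \cite{ST}, by Lam \cite{Lam},
and by Hodges and Yin \cite{HY}, whose rule can be checked in polynomial
time. One would like such a rule for every $c_d(w)$, and for the other
Lie types. We fall short of this. What we obtain is a finite set of
known cardinality, cut out by explicit equations, which is divided into
pieces of sizes $c_d(w)$. The construction works for every semisimple
group.

Several known ideas enter the proof. The finite set is the intersection
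of a fiber of Hitchin's map \cite{Hi} with a twisted cotangent space.
Very stable bundles were studied by Laumon \cite{La1}, following
Drinfeld. On a curve of genus $g\ge2$ without marked points, the degree
of Hitchin's map on the cotangent space at such a bundle is a product
like the one in \eqref{eq:main}; see \cite{BNR}. Our formula can be
regarded as a parabolic counterpart of the expectation that this degree
is the generic rank of Laumon's Eisenstein sheaves \cite{La2}. Computing
an Euler characteristic by counting the zeros of a logarithmic form is
standard \cite{CHKS}. The $S_n$-symmetry is an analogue of the
functional equation for Eisenstein series, and of the populations of
critical points of Mukhin and Varchenko \cite{MV}. The work here
consists in showing that the intersection is reduced, and that no zero
is lost or gained at the boundary.

The theorem and its applications are stated in
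Section~\ref{sec:thm}. The sum is evaluated in
Section~\ref{sec:proof}, which ends with the version for other groups.
The symmetry is proved in Section~\ref{sec:numbers}.

\section{Quantum Schubert intersections; the theorem and applications}
\label{sec:thm}

\subsection{The Main Theorem}

We identify $d$ with the vector
\[
(d_1,\,d_2-d_1,\,\dots,\,d_{n-1}-d_{n-2},\,-d_{n-1})\in\mathbb Z^n,
\]
on which $S_n$ acts by permuting the coordinates. We put $c_d(w)=0$ if
some $d_i$ is negative. Set
\[
\kappa=\tfrac{m-2}{2}\,(n-1,\,n-3,\,\dots,\,1-n),
\]
and for $x\in S_n$ write $wx=(w_1x,\dots,w_mx)$.

\begin{main}
For every $w\in(S_n)^m$, the integers $c_d(w)$ are non-negative, almost
all of them are zero, and
\[
\sum_d c_d(w)=\prod_{k=2}^n k^{\,(m-2)(k-1)-1}.
\]
They do not depend on the points $z_j$. For every $x\in S_n$,
\begin{equation}\label{eq:sym}
c_d(w)=c_{d'}(wx),\qquad\text{where}\quad d'-\kappa=x^{-1}(d-\kappa).
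\end{equation}
\end{main}

\subsection{An enumerative description of $c_d(w)$}
\label{ss:enum}

Choose a coordinate $z$ for which all $z_j$ are finite. Let
$\lambda_1,\dots,\lambda_m$ be general traceless diagonal matrices with
sum zero, and let $\lambda_{j,a}$ be the $a$th entry of $\lambda_j$. Take
the flags $E^j$ very general. Consider the tuples $(A_1,\dots,A_m)$ of
endomorphisms of $V$ such that
\begin{enumerate}
\item $A_j$ preserves $E^j$, and acts by $\lambda_{j,a}$ on
$E^j_{w_j(a)}/E^j_{w_j(a)-1}$;
\item $A_1+\dots+A_m=0$;
\item $A(z)=\sum A_j/(z-z_j)$ and $\lambda(z)=\sum\lambda_j/(z-z_j)$
have the same characteristic polynomial for all $z$.
\end{enumerate}
The eigenvalues of $A(z)$ are the entries of $\lambda(z)$, so they come
in a definite order. The corresponding invariant flag of $A(z)$ extends
to a map $\PP^1\to\Fl(V)$. We will show that the number of tuples is the
right side of \eqref{eq:main}, and that this map has degree $d$ for
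exactly $c_d(w)$ of them.

\subsection{Applications}

If $e=0$, Kleiman's theorem shows that $Z_d(w)$ consists of maps. Then
$c_d(w)$ is the coefficient of $q^d$ times the class of a point in the
quantum product of the classes of the closures of the $X^\circ_{w_j}$;
see \cite{FP}. The theorem therefore gives one bound for all the numbers
mentioned in the introduction.

\begin{cor}
Every structure constant of the classical or quantum cohomology of
$\Fl(V)$ is at most $\prod_{k=2}^nk^{k-2}$. The same bound holds for the
absolute value of the Euler characteristic of the intersection of three
Schubert cells in general position.
\end{cor}

The symmetry forces the Euler characteristics to vanish outside a region
that does not depend on $w$.

\begin{cor}
If $d-\kappa$ is not in the convex hull of the orbit $S_n\kappa$, then
$\chi(Z_d(w))=0$ for every $w$.
\end{cor}

Indeed, if $c_d(w)\neq0$, each $d'$ in \eqref{eq:sym} has non-negative
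partial sums. So $\kappa$ dominates every permutation of $\kappa-d$,
which means that $\kappa-d$ is in the convex hull. This hull is
symmetric about the origin.

As an example, let $n=2$, and suppose that $a$ of the $w_j$ are the
identity. Then $Z_d(w)$ is the complement in $\PP^{2d+1-a}$ of $m$
hyperplanes with normal crossings, so
\[
c_d(w)=\binom{m-2}{2d+1-a}.
\]
The sum over $d$ is $2^{m-3}$, and \eqref{eq:sym} is the symmetry of the
binomial coefficients.

Next let $n=m=3$, with each $w_j$ the longest permutation. Write $E^j$
as a point $p_j$ on a line $\ell_j$ in $\PP^2$. Then $Z_0(w)$ maps to
the torus $\PP^2\smallsetminus(\ell_1\cup\ell_2\cup\ell_3)$. The fibers
have Euler characteristic $-1$, except over the three lines $p_ip_j$,
where they have Euler characteristic $0$. Each of these lines meets the
torus in a line with three points removed. Hence $\chi(Z_0(w))=-3$ and
$c_0(w)=3$. This exhausts the sum, so $\chi(Z_d(w))=0$ for all $d\ne0$.

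\section{Proof of the Theorem}
\label{sec:proof}

\subsection{Geometric preliminaries}
\label{ss:prelim}

In this subsection and the next, $G$ is any simply connected semisimple
complex group. Let $\g$ be its Lie algebra and $W$ its Weyl group. Let
$r$ be its rank and $N$ the number of positive roots. Fix a
non-degenerate invariant symmetric form $\langle\ ,\ \rangle$ on $\g$;
for $SL_n$ we take the trace form. Let $p_1,\dots,p_r$ be homogeneous
generators of the invariant polynomials on $\g$, of degrees
$k_1,\dots,k_r$. Then $\sum k_i=N+r$ and $\dim\g=2N+r$.

Let $\cB$ be the variety of Borel subalgebras of $\g$. Each $\bb\in\cB$
has a canonical projection $\pi_\bb:\bb\to\hh$ to the abstract Cartan
algebra, whose kernel is the nilradical $\nn=\bb^\perp$. The Schubert
cell $X^\circ_w(\bb')$ consists of the $\bb$ such that
$\pi_{\bb'}=w\circ\pi_\bb$ on $\bb\cap\bb'$. For $SL_n$ this agrees
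with the earlier definition.

Let $M_d$ be the space of maps $F:\PP^1\to\cB$ of degree $d$. Here $d$
is an element of the coroot lattice, and $d_i$ is its pairing with the
fundamental weight $\omega_i$. A map $F$ gives subbundles
$\nn_F\subset\bb_F$ of the trivial bundle with fiber $\g$, which we also
denote by $\g$. The space $M_d$ is non-singular, with tangent space
$H^0(\g/\bb_F)$. For $G=SL_n$, let $Q^\circ_d\subset Q_d$ be the open
set of flags that are flags of subbundles near
$D=z_1+\dots+z_m$. The letter $M$ will stand for either $M_d$ or
$Q_d^\circ$.

Let $y=(\bb_1,\dots,\bb_m)\in\cB^m$, and let $\nn_j$ be the nilradical of
$\bb_j$. We always take $y$ outside countably many proper closed
subsets. By Kleiman's theorem, each evaluation map $M\to\cB^m$ is then
transverse to each product $\prod X^\circ_{w_j}(\bb_j)$. For given $w$,
let $Z\subset M$ be the inverse image of this product.

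A point $F\in M$ has Pl\"ucker vectors
$s_i\in V(\omega_i)\otimes H^0(\cO(d_i))$, each defined up to a scalar.
A tangent vector $\delta$ at $F$ gives variations $\delta s_i$, defined
up to constant multiples of $s_i$. The tuples of highest weight vectors
for a common Borel subalgebra form one $G$-orbit, with infinitesimal
stabilizer $\nn$. So on the open set of $\PP^1$ where no $s_i$ vanishes,
there is a unique section $\xi$ of $\g/\nn_F$ with
\[
\delta s_i=\xi\, s_i\qquad\text{for all } i .
\]
Another choice of the $\delta s_i$ changes $\xi$ by a constant in
$\hh=\bb_F/\nn_F$. If $F\in M_d$, every global section of $\g/\nn_F$
arises in this way.

Let $\lambda_1,\dots,\lambda_m\in\hh$ have sum zero. Suppose given
$A_j\in\bb_{F(z_j)}$ with image $\lambda_j$ in $\hh$. Then
\[
\Phi(\delta)=\sum_j\langle A_j,\xi(z_j)\rangle
\]
is a well defined linear form on $T_FM$. Let $K$ be the canonical bundle
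of $\PP^1$, and set $L=K(D)$, which has degree $m-2$. A section of $L$
is determined by its residues, and these can be any numbers with sum
zero. We write $\lambda=\sum\lambda_j\,dz/(z-z_j)$, a section of
$\hh\otimes L$. When $\sum A_j=0$, we define the section $A$ of
$\g\otimes L$ in the same way.

\begin{lemma}\label{lem:serre}
Let $F\in M_d$. Then $\Phi=0$ if and only if $\sum A_j=0$ and $A$ is a
section of $\bb_F\otimes L$. In this case the image of $A$ in
$\hh\otimes L$ is $\lambda$.
\end{lemma}

\begin{proof}
Consider the residue sequence
\[
0\to\bb_F\otimes K\to\bb_F\otimes L\to\bigoplus_j\bb_{F(z_j)}\to0 .
\]
By Serre duality, $H^1(\bb_F\otimes K)$ is dual to $H^0(\g/\nn_F)$, and
the connecting map takes $(A_j)$ to $\Phi$. So $\Phi=0$ exactly when the
$A_j$ are the residues of a section of $\bb_F\otimes L$. This section
and its image in $\hh\otimes L$ are determined by their residues.
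\end{proof}

Identify $\hh$ with its dual, and write
$\lambda_j=\sum_i\mu_{ji}\,\omega_i$. Choose a Cartan subalgebra of
$\bb_j$, and let $\Delta_{ij}$ be the coefficient in $s_i(z_j)$ of a
fixed vector of weight $w_j\omega_i$. This coefficient does not vanish
on $Z$. Since $\sum_j\mu_{ji}=0$, the form
\[
\eta=\sum_{i,j}\mu_{ji}\,d\log\Delta_{ij}
\]
does not depend on the scaling of the $s_i$. It is a regular $1$-form on
$Z$.

\begin{lemma}\label{lem:mult}
A point $F\in Z$ is a zero of $\eta$ if and only if there are
$A_j\in\bb_{F(z_j)}\cap\bb_j$, with $\pi_{F(z_j)}(A_j)=\lambda_j$, for
which $\Phi=0$ on $T_FM$. These $A_j$ are unique.
\end{lemma}

\begin{proof}
Take any $A_j\in\bb_{F(z_j)}\cap\bb_j$ with
$\pi_{F(z_j)}(A_j)=\lambda_j$. If $\delta$ is tangent to $Z$, then
$\xi(z_j)$ can be represented by an element $\zeta_j$ of $\bb_j$,
because $\bb_j+\bb_{F(z_j)}=\bb_j+\nn_{F(z_j)}$. All other weights that
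occur in $s_i(z_j)$ are higher than $w_j\omega_i$, so
\[
\delta\log\Delta_{ij}=\langle w_j\omega_i,\pi_{\bb_j}\zeta_j\rangle,
\qquad\text{while}\qquad
\langle A_j,\zeta_j\rangle=\langle w_j\lambda_j,\pi_{\bb_j}\zeta_j\rangle .
\]
Thus $\Phi$ restricts to $\eta$ on $T_FZ$.

The possible tuples $(A_j)$ form an affine space under
$\bigoplus_j\nn_{F(z_j)}\cap\nn_j$, which is the conormal space of the
product of the cells. By transversality, this conormal space maps
isomorphically onto the annihilator of $T_FZ$ in $T^*_FM$. Both
assertions follow.
\end{proof}

\begin{lemma}\label{lem:nilp}
Suppose $A_j\in\nn_j$, $\sum A_j=0$, and $p_i(A)=0$ for all $i$. Then
$A=0$.
\end{lemma}

\begin{proof}
The element $A/dz$ of $\g\otimes\C(z)$ is nilpotent. By the
Jacobson--Morozov theorem, it lies in the nilradical of a parabolic
subalgebra defined over $\C(z)$. Since $G$ is split, it also lies in the
nilradical of a Borel subalgebra defined over $\C(z)$. This gives a map
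$F:\PP^1\to\cB$ such that $A$ is a section of $\nn_F\otimes L$.

The map $F$ belongs to $Z$ for some $d$ and $w$. Take all $\lambda_j$ to
be zero. Lemma~\ref{lem:serre} gives $\Phi=0$, and the uniqueness in
Lemma~\ref{lem:mult} gives $A_j=0$ for all $j$.
\end{proof}

\subsection{Counting the zeros}
\label{ss:count}

Call $\lambda$ \emph{admissible} if the section
$\prod_{\alpha>0}\alpha(\lambda)$ of $L^N$ has only simple zeros, none
of them in $D$. This is an open condition. It holds for general
$\lambda$, since for distinct positive roots $\alpha$ and $\beta$ the
pair $(\alpha(\lambda),\beta(\lambda))$ can be any pair of sections of
$L$. From now on $\lambda$ is admissible, so each $\lambda_j$ is
regular. We choose $y$ after $\lambda$.

Let $H\subset\g\otimes H^0(L)$ be the scheme defined by the equations
\[
p_i(A)=p_i(\lambda)\quad\text{in } H^0(L^{k_i}),\qquad 1\le i\le r .
\]
On $H$, the residue $A_j$ lies in the regular semisimple orbit of
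$\lambda_j$. It belongs to a unique Borel subalgebra in which it has
image $w_j\lambda_j$. This defines a morphism $H\to\cB^m$. Its fiber
$H_y$ is the subscheme defined by the same equations in
\[
\mathbb A_y=\Bigl\{(A_j)\Bigm| A_j\in\bb_j,\ \
\pi_{\bb_j}(A_j)=w_j\lambda_j,\ \ \textstyle\sum A_j=0\Bigr\}.
\]
For $SL_n$, the points of $H_y$ are the tuples of \S\ref{ss:enum}.

\begin{lemma}\label{lem:bezout}
The scheme $H_y$ is finite, of length
$\prod_i k_i^{\,(m-2)(k_i-1)-1}$.
\end{lemma}

\begin{proof}
The intersection $\bb_1\cap\bb_2$ is a Cartan subalgebra. Its non-zero
elements have only finitely many different fixed loci in $\cB$, all of
them proper, so none of these elements lies in $\bb_3$. Taking
orthogonal complements gives $\sum\nn_j=\g$. Hence $\mathbb A_y$ is an
affine space of dimension $mN-\dim\g=(m-2)N-r$.

On $\mathbb A_y$, the section $p_i(A)-p_i(\lambda)$ vanishes on $D$. It
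therefore lies in $H^0(L^{k_i}(-D))$, a space of dimension
\[
a_i=(m-2)(k_i-1)-1 .
\]
So $H_y$ is defined by $a_i$ equations of degree at most $k_i$, for
$1\le i\le r$. The total number of equations is
$\sum a_i=(m-2)N-r$. Their homogeneous parts of degree $k_i$ are the
coordinates of $p_i(A)$, on the vector space of tuples with
$A_j\in\nn_j$ and $\sum A_j=0$. By Lemma~\ref{lem:nilp}, these parts
have no common zero except the origin. There are thus no solutions at
infinity, and B\'ezout's theorem applies.
\end{proof}

Recall that an element of $\g$ is \emph{regular} if its centralizer has
dimension $r$.

\begin{lemma}\label{lem:regular}
The scheme $H_y$ is reduced, and each $A\in H_y$ is regular at every
point of $\PP^1$.
\end{lemma}

\begin{proof}
Let $A\in H$, and let $S$ be the set of points where $A$ is not regular.
It is contained in the fixed finite set of zeros of
$\prod\alpha(\lambda)$. At $x\in S$ exactly one positive root vanishes
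on $\lambda$. So the semisimple part of $A(x)$ has a centralizer of
semisimple rank one, and the nilpotent part of $A(x)$ must be zero.
Therefore $A(x)$ lies in a semisimple orbit of dimension $2N-2$, which
is determined by $\lambda(x)$.

The differentials of the $p_i$ along $A$ give a map
\[
dp:\g\otimes L\longrightarrow\bigoplus_i L^{k_i}.
\]
Its kernel $\cK$ is a subbundle of rank $2N$, and $T_AH=H^0(\cK)$. By
Kostant's criterion \cite{Ko}, the $dp_i$ are independent exactly at
the regular elements of $\g$. The Gram determinant
$\det\langle dp_i,dp_{i'}\rangle$ along $A$ is a non-zero constant times
$\prod\alpha(\lambda)^2$, which has only double zeros. It follows that
$dp_1\wedge\dots\wedge dp_r$ has a simple zero at each point of $S$, and
no other zeros. The cokernel of $dp$ thus has length $|S|$, and
\[
\deg\cK=(m-2)N+|S|,\qquad \chi(\cK)=mN+|S| .
\]

The image of $\operatorname{ad}A:\g\to\g\otimes L$ is a globally
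generated subsheaf of $\cK$ of full rank. Let $\cK'\subset\cK$ be the
sheaf of sections whose value at each $x\in S$ lies in $[\g,A(x)]$. It
has colength $2|S|$. It contains the image of $\operatorname{ad}A$, so
$H^1(\cK')=0$. Hence
\[
\dim H^0(\cK')=mN-|S| .
\]

Let $H_S\subset H$ be the reduced locus where the non-regular set is
exactly $S$. On $H_S$ each value $A(x)$, for $x\in S$, stays in a fixed
orbit. So $T_AH_S\subset H^0(\cK')$. If $S\ne\emptyset$, this gives
$\dim H_S<mN=\dim\cB^m$, and $H_S$ does not meet $H_y$.

If $S=\emptyset$, then $\dim T_AH=mN$. Counting equations shows that the
dimension of $H$ at $A$ is at least
\[
(m-1)(2N+r)-\sum_i\bigl((m-2)k_i+1\bigr)=mN .
\]
So $H$ is non-singular at $A$. By generic smoothness, $H_y$ is reduced.
\end{proof}

\begin{lemma}\label{lem:count}
The zeros of $\eta$ on the varieties $Z\subset M_d$, for all $d$
together, correspond bijectively to the points of $H_y$. They are all
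simple zeros.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:mult} and \ref{lem:serre}, a zero $F$ determines a
point $A\in H_y$. Conversely, let $A\in H_y$. Over the regular
semisimple locus, the map $(\bb,a)\mapsto(a,\pi_\bb a)$ is an
isomorphism from the variety of pairs with $a\in\bb$ to
$\g\times_{\hh/W}\hh$. So there is a unique map $F:\PP^1\to\cB$ such
that $A$ is a section of $\bb_F\otimes L$ with image $\lambda$. The
element $A_j$ has image $\lambda_j$ for $F(z_j)$ and $w_j\lambda_j$ for
$\bb_j$. Since $\lambda_j$ is regular, $F(z_j)$ is in
$X^\circ_{w_j}(\bb_j)$. By the same two lemmas, $F$ is a zero of $\eta$,
and the two constructions are inverse to each other.

A tangent vector to the zero scheme of $\eta$ is a deformation
$F_\epsilon$ of $F$ over $\C[\epsilon]/(\epsilon^2)$ along which $\eta$
vanishes. The proofs of Lemmas \ref{lem:serre} and \ref{lem:mult} apply
over this ring. Indeed, the conormal sequence of $Z$ is an exact
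sequence of vector bundles, and $H^1(\g/\nn_F)=0$, so that the
cohomology groups used are free and commute with base change. We obtain
a deformation $A_\epsilon$ of $A$ in $H_y$, which is trivial by
Lemma~\ref{lem:regular}. The isomorphism above shows that $A_\epsilon$
determines $F_\epsilon$ over a dense open set of $\PP^1$. So
$F_\epsilon$ is trivial as well.
\end{proof}

\subsection{Proof of the product formula}

Now let $G=SL_n$ and $M=Q_d^\circ$, so that $Z=Z_d(w)$. In this case
$\mu_{ji}=\lambda_{j,i}-\lambda_{j,i+1}$. We first show that passing
from maps to flags of subsheaves creates no new zeros.

\begin{lemma}\label{lem:maps}
Every zero of $\eta$ on $Z_d(w)$ is a flag of subbundles.
\end{lemma}

\begin{proof}
Let $F$ be a zero, with $A_j$ and $\Phi$ as in Lemma~\ref{lem:mult}. Let
$\bar F$ be the flag of saturations of the $F_i$. The tangent space of
$Q_d$ at $F$ is $H^0(\cT)$, where $\cT$ is the sheaf of compatible
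families of maps $F_i\to F_n/F_i$. Let $\cT_0$ be the image of
$\g\to\cT$. Then $H^1(\cT_0)=0$, and $\cT/\cT_0$ is a torsion sheaf.

Suppose a tangent vector $\delta$ is induced near a point $x$ by a
regular section $\zeta$ of $\g$. Then near $x$ we have
$\delta s_i=\zeta s_i+f_is_i$, with regular functions $f_i$. Therefore
$\xi$ extends over $x$ as a section of $\g/\nn_{\bar F}$.

In particular, each $\delta\in H^0(\cT_0)$ gives a global section of
$\g/\nn_{\bar F}$. The natural surjection $\cT_0\to\g/\bb_{\bar F}$ has
torsion kernel, so it is surjective on global sections. Hence the form
defined by the $A_j$ on the tangent space at $\bar F$ is zero. By
Lemma~\ref{lem:serre}, $A$ preserves $\bar F$ and belongs to $H_y$. By
Lemma~\ref{lem:regular}, it is everywhere regular.

Suppose $F\neq\bar F$. Let $k$ be the largest index with
$F_{k-1}\ne\bar F_{k-1}$, and let $x$ be a point where these sheaves
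differ; note that $x\notin D$. Let $\lambda^{(k)}\in H^0(L)$ be the
$k$th entry of $\lambda$, and consider
\[
b=A-\lambda^{(k)}:F_k\longrightarrow\bar F_{k-1}\otimes L .
\]
The eigenspaces of $A(x)$ are one-dimensional, so $b$ is surjective at
$x$. Viewed as a rational map to $F_{k-1}\otimes L$, it therefore has a
pole at $x$. We can then find a map $\phi:F_{k-1}\to F_k$, defined near
$x$, with
\[
\Res_x\tr(b\phi)\ne0 .
\]
This map gives a local section $\tau$ of $\cT$, which is $\phi|_{F_i}$
for $i<k$ and zero for $i\ge k$. Since $H^1(\cT_0)=0$, there is a
$\delta\in H^0(\cT)$ that is congruent to $\tau$ modulo $\cT_0$ at $x$
and lies in $\cT_0$ elsewhere.

Let $\xi$ be the corresponding rational section. The $1$-form
$\langle A,\xi\rangle$ is regular outside $D\cup\{x\}$, and the sum of
its residues on $D$ is $\Phi(\delta)=0$. To find its residue at $x$,
extend $\phi$ to a rational endomorphism $\zeta$ of $F_n$ that preserves
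$F_i$ for $i\ge k$, has trace zero on $F_k$, and acts by zero on
$F_i/F_{i-1}$ for $i>k$. Then $\xi-\zeta$ is regular at $x$, and
\[
\langle A,\zeta\rangle=\tr(A\zeta|_{F_k})
=\tr\bigl((A-\lambda^{(k)})\zeta|_{F_k}\bigr)=\tr(b\phi).
\]
So the residue at $x$ is not zero. This contradicts the residue theorem.
\end{proof}

\begin{lemma}\label{lem:compact}
There is a non-singular projective compactification $\bar Z$ of
$Z_d(w)$ whose boundary $\partial$ is a divisor with simple normal
crossings, such that $\eta$ has logarithmic poles along $\partial$, with
a non-zero constant residue on every component.
\end{lemma}

\begin{proof}
A point $F\in Q_d$ gives, for each $j$, a sequence of linear maps of
fibers
\begin{equation}\label{eq:fibers}
F_1(z_j)\to F_2(z_j)\to\dots\to F_n(z_j)=V,
\end{equation}
which need not be injective. Let $\bar Z$ parameterize $F$ together with
an increasing filtration of each $F_i(z_j)$, subject to three
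conditions. The filtration of $F_i(z_j)$ has one-dimensional jumps at
$w_j(1),\dots,w_j(i)$. The filtration of $F_n(z_j)$ is $E^j$. The maps
\eqref{eq:fibers} preserve the filtrations. This is a projective scheme.

For $a\le i<n$, let $t^j_{i,a}$ be the map induced by
$F_i(z_j)\to F_{i+1}(z_j)$ on the graded pieces of index $w_j(a)$. It is
a section of a line bundle on $\bar Z$. All these sections are non-zero
exactly when the maps \eqref{eq:fibers} are injective and the
filtrations are induced from the $E^j$. This open set is $Z_d(w)$.

Let $\mathcal M$ be the stack of sequences $F_1\to\dots\to F_n$ of
vector bundles on $\PP^1$, of ranks $1,\dots,n$, with generically
injective maps. Let $\mathcal C$ be the stack of arbitrary sequences of
linear maps between vector spaces of these dimensions. Restriction to
$D$ gives a morphism $\mathcal M\to\mathcal C^m$. The obstructions to
lifting deformations along it lie in the second hypercohomology of the
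complex of sheaves
\[
\bigoplus_i\End(F_i)(-D)\longrightarrow\bigoplus_i\Hom(F_i,F_{i+1})(-D).
\]
This group is $H^1$ of the cokernel. A sequence of injective linear maps
is rigid, so the cokernel is a torsion sheaf. Hence the morphism is
smooth.

Adding the filtrations replaces the $j$th factor $\mathcal C$ by the
quotient of a vector space of staircase matrices by a product of Borel
groups. On this vector space the $t^j_{i,a}$ are distinct matrix
entries. So the corresponding base change of $\mathcal M$ is smooth, and
on it the $t^j_{i,a}$ define non-singular divisors that meet
transversally. The open substack where $F_n$ is trivial and the degree
is $d$ is the quotient by $GL_n$ of the total space of the family of
schemes $\bar Z$ over $\Fl(V)^m$. Apply generic smoothness to this total
space and to all intersections of the divisors. For general flags, we
find that $\bar Z$ is non-singular and that the $t^j_{i,a}$ define a
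divisor with simple normal crossings.

The minor $\Delta_{ij}$ is the determinant of a triangular matrix. Up to
a local unit,
\[
\Delta_{ij}=\prod_{a\le i\le k<n}t^j_{k,a}.
\]
Thus $\eta$ has logarithmic poles, and its residue along $t^j_{k,a}=0$
is
\[
\sum_{i=a}^k\mu_{ji}=\lambda_{j,a}-\lambda_{j,k+1}.
\]
This is not zero, since $\lambda_j$ is regular.
\end{proof}

We can now prove \eqref{eq:main}. By Lemma~\ref{lem:compact}, $\eta$ is
a section of $\Omega^1_{\bar Z}(\log\partial)$ with no zero on
$\partial$. By Lemmas \ref{lem:maps} and \ref{lem:count}, its zeros are
simple, and they correspond to the points of $H_y$ whose flag has degree
$d$. The logarithmic Gauss--Bonnet formula (see \cite{CHKS}) shows that
their number is
\[
\int_{\bar Z}c_e\bigl(\Omega^1_{\bar Z}(\log\partial)\bigr)
=(-1)^e\chi\bigl(Z_d(w)\bigr)=c_d(w).
\]
This proves the description in \S\ref{ss:enum}, and with it the
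non-negativity. By Lemmas \ref{lem:bezout} and \ref{lem:regular}, the
sum over $d$ is $\prod k_i^{\,(m-2)(k_i-1)-1}$. For $SL_n$ the degrees
$k_i$ are $2,\dots,n$, which gives \eqref{eq:main}.

\subsection{A generalization}

For arbitrary $G$ and $w\in W^m$, define $c_d(w)$ to be the number of
zeros of $\eta$ on $Z\subset M_d$, for admissible $\lambda$ and general
$y$. We have just seen that this agrees with the first definition when
$G=SL_n$. When $Z$ is finite, each of its points is a zero, so $c_d(w)$
is again a Gromov--Witten invariant. Let $\kappa=(m-2)\rho^\vee$, where
$\rho^\vee$ is half the sum of the positive coroots.

\begin{thm}
For every simply connected semisimple group $G$ and every $w\in W^m$,
\[
\sum_d c_d(w)=\prod_{i=1}^r k_i^{\,(m-2)(k_i-1)-1}.
\]
The numbers $c_d(w)$ do not depend on $\lambda$ or on the points $z_j$,
and they satisfy \eqref{eq:sym} for all $x\in W$.
\end{thm}

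The formula follows from Lemmas \ref{lem:bezout}, \ref{lem:regular}, and
\ref{lem:count}. The other assertions are proved in the next section,
which also completes the proof of the Main Theorem. For general $G$ we
do not claim an interpretation of $c_d(w)$ as an Euler characteristic.

\section{On the numbers $c_d(w)$}
\label{sec:numbers}

We first show that the numbers do not depend on $z=(z_1,\dots,z_m)$ or
$\lambda$. For given $z$, $\lambda$, and $y$, there are finitely many
zeros of $\eta$ in all degrees together. They are simple, and the
evaluation maps are transverse there. By the implicit function theorem,
these zeros persist, with the same degrees, for all $(z',\lambda',y')$
close to $(z,\lambda,y)$. For each such $(z',\lambda')$ we can choose
$y'$ very general and close to $y$. It follows that each $c_d(w)$ is at
least as large for $(z',\lambda')$ as for $(z,\lambda)$. The two sums
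over $d$ are equal, so all these inequalities are equalities. The
numbers are therefore locally constant on the space of admissible pairs
$(z,\lambda)$, which is connected.

We turn to \eqref{eq:sym}. Replacing $(w,\lambda)$ by
$(wx,x^{-1}\lambda)$ changes neither the space $\mathbb A_y$ nor the
equations of $H_y$. So each $A\in H_y$ determines two maps $F$ and $F'$
to $\cB$, for which $A$ has images $\lambda$ and $x^{-1}\lambda$. It
suffices to show that their degrees satisfy
$d'-\kappa=x^{-1}(d-\kappa)$. By induction on the length of $x$, we may
assume that $x$ is the reflection in a simple root $\alpha$.

Let $\cB\to\mathcal P$ be the $\PP^1$-bundle associated to $\alpha$. The
maps $F$ and $F'$ have the same projection to $\mathcal P$. Hence $d'-d$
is a multiple of $\alpha^\vee$, and $F$ and $F'$ define sections $C$ and
$C'$ of a ruled surface $\Sigma\to\PP^1$. Let $T$ be the relative
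tangent bundle of $\Sigma$. Then
\[
C^2=T\cdot C=\alpha(d),\qquad (C')^2=T\cdot C'=\alpha(d').
\]

The action of $A$ on the fibers of $\Sigma$ gives a section of
$T\otimes L$. On a general fiber it has simple zeros at $C$ and $C'$. It
vanishes identically on no fiber, because $A$ is everywhere regular by
Lemma~\ref{lem:regular}, and a regular element lies in only finitely
many Borel subalgebras. Its divisor is therefore $C+C'$. Intersecting
with $C$ gives $C\cdot C'=m-2$. Since $C-C'$ is numerically a multiple
of a fiber, its square is zero, and so
\[
\alpha(d)+\alpha(d')=2(m-2)=2\,\alpha(\kappa).
\]
Together with $d'-d\in\mathbb Z\alpha^\vee$, this says that $d'-\kappa$
is the reflection of $d-\kappa$ in $\alpha$, as required.

For example, let $m=3$, and let $w_0$ be the longest element of $S_n$.
Taking $d=0$ and $x=w_0$ shows that the intersection number of three
Schubert varieties whose codimensions add up to $\binom n2$ is also the
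signed Euler characteristic of $Z_{2\kappa}(ww_0)$. This is a space of
flags of subsheaves of degrees $d_i=i(n-i)$. In particular, every quiver
coefficient of \cite{BF} is such an Euler characteristic.

\end{document}
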